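\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
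\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hodge Structures and Theta Lifting for Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{theta lift; unitary Shimura variety; Hodge structure; Betti rationality}

\begin{abstract}
We prove that theta lifting between compact unitary Shimura varieties of any ranks and signatures respects rational Hodge structures, up to an explicit twist of CM type. A nonzero lift to an equal or larger signature is injective on cohomology. We also prove that the theta kernel comes from integral Betti cohomology, so that torsion classes can be lifted.
\end{abstract}
\maketitle

\section*{Introduction}

The subject of this article is the effect of theta lifting on the cohomology of unitary Shimura varieties. We show that the lifting respects Hodge structures. Let $k$ be a totally real field and $E$ a CM quadratic extension of $k$. Let $X$ and $Y$ be anisotropic Hermitian spaces over $E$, with signatures $(r_v,s_v)$ and $(p_v,q_v)$ at the real places $v$. Write $H^i(X)$ and $H^i(Y)$ for the cohomology, with constant coefficients, of the Shimura varieties of the unitary groups $G(X)$ and $G(Y)$. For splitting characters of the appropriate infinity type (Sec.~\ref{sec:fock}), each finite Schwartz function $\phi$ gives a theta lift
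\[
\theta_\phi:H^i(X,\C)\longrightarrow H^{i+d}(Y,\C),\qquad
d=\sum_v\bigl(r_v(q_v-s_v)+s_v(p_v-r_v)\bigr).
\]
We define a rational Hodge structure $N$ of CM type and weight $d$, and prove that $\theta_\phi$ is a linear combination of maps induced by morphisms of \emph{rational} Hodge structures $H^i(X,\Q)\otimes N\to H^{i+d}(Y,\Q)$ (Thm.~\ref{thm:hodge}). Thus theta lifting commutes with the Mumford--Tate group up to a character. If the signatures agree, there is no twist and the lifting is given by Hodge classes.

Suppose that $r_v\le p_v$ and $s_v\le q_v$ for all $v$. Then the lifting is injective on the cohomology of every automorphic representation whose theta lift is nonzero (Thm.~\ref{thm:embed}). The representation need not be tempered, and the degree is arbitrary. It follows, for instance, that once $\dim Y\ge 2\dim X+2$ the Hodge structure of every tempered representation of $G(X)$ occurs, up to the twist, in the cohomology attached to $Y$ (Cor.~\ref{cor:tempered}). Finally, the theta kernel has an integral refinement, which defines theta lifts of torsion classes (Thm.~\ref{thm:integral}).

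Our starting point is the theorem of Wu \cite{Wu} that a nonzero cuspidal theta lift between unitary groups is irreducible. Wu proposed applying it to theorems of Hodge type on unitary Shimura varieties, and such theorems were obtained in low degrees by Bergeron, Millson and M{\oe}glin \cite{BMM}. Irreducibility identifies the Hecke module of a theta lift, and the work of Li \cite{Li} identifies its Hodge types. Neither describes the rational structure on Betti cohomology. For the Albanese varieties of ball quotients, which come from $\dim X=1$, the answer is of CM type \cite{MR}. Harris \cite{Ha} proved rationality of theta lifts for a different rational structure, that of coherent cohomology.

The closest earlier result is due to Ichino and Prasanna \cite{IP}. They asked whether functoriality for Shimura varieties is induced by algebraic cycles, or at least by Hodge classes. They constructed such classes for the Jacquet--Langlands correspondence for $\GL_2$, by restriction from a unitary group in four variables. Sweeting \cite{Sw} treated Yoshida lifts to $\mathrm{GSp}_4$. Our theorems give Hodge classes for the unitary theta correspondence in all ranks and signatures. The proofs use neither the trace formula nor the endoscopic classification.

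Let us explain the method. The difficulty is that a theta lift is a transcendental integral, and that the Hecke operators do not separate its kernel from the other classes on the product of the two varieties. As in \cite{IP} we obtain the class from a larger unitary group, but we use $W=\Hom_E(X,Y)$ in place of a direct sum. On the unitary group of $W$ there are the holomorphic theta forms of Kazhdan \cite{Ka}, Borel--Wallach \cite{BW} and Anderson \cite{An}. The map from the product of the symmetric domains of $X$ and $Y$ to that of $W$ is in general not holomorphic. Nevertheless the pullback of these forms has pure Hodge type (Lemma~\ref{lem:type}), and it is our kernel. For definite $X$ it is a product of forms of the kind studied in \cite{Be,BMM}.

To reach the rational structure we construct the same class algebraically. An arithmetic group $\Gamma$ acts on a fixed CM abelian variety $(W\otimes\R)/\Lambda$ and preserves a nondegenerate line bundle, which is in general not ample. The bundle has cohomology in a single degree, and restriction to the origin turns this cohomology into cohomology of $\Gamma$. We show that the result is the theta kernel (Prop.~\ref{prop:compare}). The idea of obtaining classes of arithmetic groups from equivariant coherent cohomology of a CM abelian variety is due to Kings and Sprang \cite{KS}, who used it for Eisenstein classes. The description of the Dolbeault complex by the Heisenberg group goes back to Cartier \cite{Ca}. Since the construction is algebraic, every $\Aut(\C)$-conjugate of a kernel is again a kernel, and so again has pure type. This gives the Hodge property. Injectivity comes from the shape of the Schwartz form, which at one point of the Fock model is the form dual to the graph of an embedding $X_v\to Y_v$.

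Together with the Hodge conjecture, our results predict that theta lifting is induced by algebraic cycles on the product of the two Shimura varieties with a CM abelian variety. We do not construct these cycles, and we do not prove that the classes are Galois equivariant in \'etale cohomology.

\section{Notation}
\label{sec:notation}

Let $E/k$ be as above and let $\A=k_\infty\times\A_f$ be the adeles of $k$. Let $X$ and $Y$ be nondegenerate Hermitian spaces over $E$ of dimensions $n$ and $m$. They are assumed anisotropic only where we say so. Hermitian forms are linear in the first variable. The isometry groups act on the left, and we put $G=G(X)\times G(Y)$.

For $\tau:E\to\C$ put $X_\tau=X\otimes_{E,\tau}\C$. At each real place $v$ fix an orthogonal decomposition of $X\otimes k_v$ into a positive and a negative definite subspace. It gives $X_\tau=X_\tau^+\oplus X_\tau^-$, with summands of dimensions $r_v$ and $s_v$, for both $\tau$ above $v$. Let $K_X\subset G(X)(k_\infty)$ be the stabiliser of these decompositions, $\fg_X=\fk_X\oplus\fp_X$ the complexified Lie algebra and $\cD_X$ the symmetric space. For any CM type $\Phi$ of $E$ we have $\fg_X=\bigoplus_{\tau\in\Phi}\End(X_\tau)$.

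Fix one embedding $\tau_v$ above each $v$. We give $\cD_X$ the complex structure for which $\Hom(X_\tau^-,X_\tau^+)$ consists of holomorphic tangent vectors if $\tau=\tau_v$, and hence of antiholomorphic ones if $\tau=\bar\tau_v$. Its dimension is $d_X=\sum_v r_vs_v$. We use the same notation for $Y$, and put $K=K_X\times K_Y$, $\fp=\fp_X\oplus\fp_Y$ and $\cD=\cD_X\times\cD_Y$. For neat compact open subgroups $U$ put
\[
S_U(X)=G(X)(k)\backslash \cD_X\times G(X)(\A_f)/U,\qquad
H^i(X,R)=\varinjlim_U H^i(S_U(X),R).
\]

Suppose that $X$ is anisotropic. Then $S_U(X)$ is a projective manifold. If $\cA_X$ is the space of automorphic forms on $G(X)$, Matsushima's formula reads
\begin{equation}\label{eq:matsushima}
H^i(X,\C)=\bigoplus_{\pi_\infty,\pi_f}H^i(\pi_\infty)\otimes\Hom(\pi_\infty\otimes\pi_f,\cA_X)\otimes\pi_f .
\end{equation}
Here $H^i(\pi_\infty)$ is the $(\fg_X,K_X)$-cohomology of the irreducible unitary module $\pi_\infty$. It vanishes unless $\pi_\infty$ has the infinitesimal character of the trivial representation. If the Casimir operator acts by zero, it equals $(\pi_\infty\otimes\ext^i\fp_X^*)^{K_X}$. See \cite{BW}.

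Put $W=\Hom_E(X,Y)$, with the Hermitian form $h(w,w')=\tr(w'^*w)$ and the action $(g_1,g_2)w=g_2wg_1^{-1}$ of $G$. For $\delta\in E^\times$ with $\bar\delta=-\delta$ put
\[
B=\tr_{E/\Q}(\delta h),\qquad \Phi=\Phi(\delta)=\{\tau:\im\tau(\delta)<0\}.
\]
Then $B$ is a symplectic form on $W$ and $\Phi$ is a CM type. Varying $\delta$ has the same effect as varying the additive character in the Weil representation. We regard $V=W\otimes_\Q\R$ as the complex vector space $\bigoplus_{\tau\in\Phi}\Hom(X_\tau,Y_\tau)$. The Hermitian form $H=\sum_{\tau\in\Phi}2|\tau(\delta)|h_\tau$ on $V$ has imaginary part $B$. It is positive on $V^+$ and negative on $V^-$, where
\[
V^\pm=\bigoplus_{\tau\in\Phi}\bigl(\Hom(X_\tau^+,Y_\tau^\pm)\oplus\Hom(X_\tau^-,Y_\tau^\mp)\bigr).
\]
Put
\[
\nu=\dim V^-=\sum_v(r_vq_v+s_vp_v),\qquad
\nu_\Phi=\sum_{\tau_v\in\Phi}r_vq_v+\sum_{\tau_v\notin\Phi}s_vp_v .
\]
Then $\nu_\Phi+\nu_{\bar\Phi}=\nu$ and $d=\nu-2d_X$.

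Let $N_\C$ have a basis $\varepsilon_\Phi$ indexed by all CM types of $E$. Let $\Aut(\C)$ act on it by $\sigma(z\varepsilon_\Phi)=\sigma(z)\varepsilon_{\sigma\Phi}$. The invariants form a rational structure $N$. We make $N$ a Hodge structure of weight $d$ by giving $\varepsilon_\Phi$ the type $(\nu_\Phi-d_X,\nu_{\bar\Phi}-d_X)$. It is of CM type, because coordinatewise multiplication makes $N$ an \'etale algebra which acts on itself by Hodge endomorphisms.

Let $\MT$ be the group of complex points of the Tannaka group of the category of direct sums of pure rational Hodge structures. It acts on the complexification of each such structure through its Mumford--Tate group. On the line $\C\varepsilon_\Phi$ it acts by a character $\eta_\Phi$. If $X$ and $Y$ have the same signatures, then $N$ has type $(0,0)$ and $\eta_\Phi=1$.

\section{Weil Representation}

\subsection{Fock Model}
\label{sec:fock}

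Let $\psi$ be the character of $\Q\backslash\A_\Q$ with $\psi_\infty(t)=e^{2\pi it}$. Let $\rho$ be the Schr\"odinger representation of the adelic Heisenberg group of $(W,B)$, so that
\[
\rho(w)\rho(w')=\psi(\tfrac12B(w,w'))\,\rho(w+w').
\]
It acts on a Schwartz space $\omega=\omega_\infty\otimes\omega_f$, and the theta functional $\theta:\omega\to\C$ is invariant under $\rho(W)$. A pair $(\chi_1,\chi_2)$ of unitary splitting characters \cite{Ku} gives an action of $G(\A)$ on $\omega$. It satisfies $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$, and $\theta$ is $G(k)$-invariant.

For $w\in V$ define operators on $\omega_\infty$ by
\[
D(w)=\tfrac12\bigl(d\rho(w)+i\,d\rho(iw)\bigr),\qquad t(w)=\pi^{-1}D(w)^* .
\]
From $[d\rho(w),d\rho(w')]=2\pi iB(w,w')$ we get
\[
[D(w),D(w')]=[t(w),t(w')]=0,\qquad [D(w),t(w')]=H(w',w).
\]
Choose orthogonal bases $(e_a)$ of $V^+$ and $(f_1,\dots,f_\nu)$ of $V^-$ with $H(e_a,e_a)=1$ and $H(f_b,f_b)=-1$. The vacuum vector is killed by the $D(e_a)$ and the $t(f_b)$. It generates the Fock space $\cF=\C[x,y]\subset\omega_\infty$, on which
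\[
t(e_a)=x_a,\qquad D(e_a)=\partial_{x_a},\qquad D(f_b)=-y_b,\qquad t(f_b)=-\partial_{y_b}.
\]
We put $\cP=\C[x]\subset\cF$.

The operators $t(w)$ and $D(w)$ generate the algebra of polynomial differential operators on the ring $\Sym(V)$. We let $\End(V)$ act through its natural embedding in this algebra as linear vector fields:
\begin{equation}\label{eq:gl}
T\longmapsto\sum_a t(Te_a)\,\partial_{x_a}+\sum_b t(Tf_b)\,y_b .
\end{equation}
This differs from the usual symmetrised action by the scalar $-\frac12\tr T$. It therefore integrates to a representation of $\rU(V)$ on $\omega_\infty$, namely the oscillator representation twisted by $\det^{-1/2}$. Under $\rU(V^+)\times\rU(V^-)$ we have
\begin{equation}\label{eq:Ktypes}
\cF=\Sym(V^+)\otimes\Sym((V^-)^*)\otimes(\det V^-)^{-1}.
\end{equation}

We call $(\chi_1,\chi_2)$ \emph{adapted} to $\delta$ if $G(k_\infty)$ acts on $\omega_\infty$ through this representation of $\rU(V)$. This is a condition on infinity types only. At each real place they must be $(z/|z|)^{\pm m}$ and $(z/|z|)^{\pm n}$, with signs determined by $\delta$.

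Adapted pairs exist. Indeed, for any pair the two actions of $G(k_\infty)$ differ by a character, which factors through the two determinants. Changing $\chi_1$ or $\chi_2$ twists the action by an arbitrary automorphic character of $\rU(1)$ composed with the corresponding determinant \cite{Ku}. Every character of the compact group $\rU(1)(k_\infty)$ extends to an automorphic character. From now on all pairs are adapted.

\subsection{Schwartz Form}

Consider the complex $\cK^\bullet=\omega_\infty\otimes\ext^\bullet V$ with differential
\[
d_0=\sum_a\partial_{x_a}e_a+\sum_by_bf_b ,
\]
where vectors act by exterior multiplication. The differential commutes with $\rU(V)$.

An element $T=(T',T'')$ of $\fp$ acts on $V$ by $w\mapsto T''w-wT'$, and exchanges $V^+$ and $V^-$. Define $\xi_{ab},\xi'_{ab}\in\fp^*$ by
\[
Tf_b=\sum_a\xi_{ab}(T)e_a,\qquad Te_a=\sum_b\xi'_{ab}(T)f_b .
\]
The $G(k_\infty)$-invariant differential forms on $\cD$ with values in $\cK^\bullet$ make up the complex $(\omega_\infty\otimes\ext(V\oplus\fp^*))^K$. By \eqref{eq:gl} its total differential is
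\begin{equation}\label{eq:total}
d_0+\sum_{a,b}\xi_{ab}\bigl(x_ay_b+e_a\iota(f_b)\bigr)
+\sum_{a,b}\xi'_{ab}\bigl(-\partial_{x_a}\partial_{y_b}+f_b\iota(e_a)\bigr).
\end{equation}
Here $\iota(e_a)$ and $\iota(f_b)$ are the contractions with the dual basis. Put
\[
\gamma_b=\sum_ax_a\xi_{ab},\qquad
\varphi=\gamma_1\wedge\dots\wedge\gamma_\nu,\qquad
\tilde\varphi=(f_1+\gamma_1)\wedge\dots\wedge(f_\nu+\gamma_\nu).
\]
Both $\varphi$ and $\tilde\varphi$ have coefficients in $\cP$. They are $K$-invariant because of the last factor in \eqref{eq:Ktypes}.

\begin{lemma}\label{lem:closed}
The element $\tilde\varphi$ is a cocycle for \eqref{eq:total}. In particular $\varphi$ is a closed $\nu$-form on $\cD$ with values in $\omega_\infty$.
\end{lemma}

\begin{proof}
The last sum in \eqref{eq:total} kills $\tilde\varphi$, which involves no $y_b$ and no $e_a$. The remaining terms containing $y$ add up to $\sum_by_b(f_b+\gamma_b)$. They kill $\tilde\varphi$ because each $f_b+\gamma_b$ is already a factor of it. What is left is the odd derivation
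\[
\sum_ae_a\partial_{x_a}+\sum_{a,b}\xi_{ab}e_a\iota(f_b)
\]
of $\cP\otimes\ext(V\oplus\fp^*)$. It sends $f_b+\gamma_b$ to $\sum_a(\xi_{ab}\wedge e_a+e_a\wedge\xi_{ab})=0$. The second assertion follows on taking components of degree zero in $V$.
\end{proof}

\begin{lemma}\label{lem:type}
The form $\varphi$ has Hodge type $(\nu_\Phi,\nu_{\bar\Phi})$ on $\cD$.
\end{lemma}

\begin{proof}
We have $\gamma_b(T)=t(T''f_b-f_bT')$. Choose each $f_b$ in one of the summands of $V^-$. Let $\tau\in\Phi$ lie above $v$. Suppose that $f_b\in\Hom(X_\tau^+,Y_\tau^-)$. Then $\gamma_b(T)$ depends only on the components of $T'$ in $\Hom(X_\tau^-,X_\tau^+)$ and of $T''$ in $\Hom(Y_\tau^-,Y_\tau^+)$. If $f_b\in\Hom(X_\tau^-,Y_\tau^+)$, it depends only on the opposite components. So for $\tau=\tau_v$ we get $r_vq_v$ factors of type $(1,0)$ and $s_vp_v$ factors of type $(0,1)$. For $\tau=\bar\tau_v$ the types are exchanged.
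\end{proof}

\subsection{Local Lifting of Cohomology}

In this subsection we assume that
\begin{equation}\label{eq:signature}
r_v\le p_v\quad\text{and}\quad s_v\le q_v\qquad\text{for all real places }v.
\end{equation}
Fix a generator of $\ext^{2d_X}\fp_X^*$. For $\alpha\in\ext^i\fp_X^*$ let $\varphi\cdot\alpha\in\cP\otimes\ext^{i+d}\fp_Y^*$ be the coefficient of this generator in $\varphi\wedge\alpha$.

\begin{lemma}\label{lem:graph}
The map $\alpha\mapsto\varphi\cdot\alpha$ is injective.
\end{lemma}

\begin{proof}
By \eqref{eq:signature} we may identify $X_\tau^\pm$ with a subspace of $Y_\tau^\pm$. Let $\pr:Y_\tau\to X_\tau$ be the orthogonal projection. We evaluate the polynomials in $\cP$ at the linear form $w\mapsto\sum_\tau\tr(\pr\circ w_\tau)$ on $V^+$.

Take an orthogonal basis of $Y_\tau$, consisting of vectors of $Y_\tau^+$ and $Y_\tau^-$, whose first $n$ members are a basis of $X_\tau$. Up to scalars we may take for the $f_b$ the matrix units $E_{lj}$, where $j\le n$, $l\le m$, and the $j$-th and $l$-th basis vectors have opposite signs. After evaluation, the corresponding $\gamma_b$ becomes
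\[
T\longmapsto\tr\bigl(\pr\circ(T''E_{lj}-E_{lj}T')\bigr)=
\begin{cases}T''_{jl}-T'_{jl}&\text{if }l\le n,\\ T''_{jl}&\text{if }l>n.\end{cases}
\]
As $\tau$ varies, the $T'_{jl}$ which occur here form a basis of $\fp_X^*$. The $T''_{jl}$ are linearly independent in $\fp_Y^*$.

In the presence of all the factors $T''_{jl}-T'_{jl}$, we may replace $\alpha$ by the form $\alpha''$ obtained by substituting $T''_{jl}$ for $T'_{jl}$. Hence the value of $\varphi\cdot\alpha$ is a nonzero constant times $\alpha''\wedge\bigwedge_{l>n}T''_{jl}$. This is nonzero if $\alpha\ne0$.
\end{proof}

The next lemma is a special case of Howe's theory of joint harmonics \cite{Ho}. A subscript $\kappa$ denotes an isotypic component.

\begin{lemma}\label{lem:generate}
If a $K_X$-type $\kappa$ occurs in $\cP$, then $\cF_\kappa=U(\fg_Y)\cP_\kappa$.
\end{lemma}

\begin{proof}
We may ignore the character in \eqref{eq:Ktypes}. Under $\prod_\tau\GL(X_\tau^+)\times\GL(X_\tau^-)$, the variables $x$ span copies of the $(X_\tau^\pm)^*$ and the variables $y$ span copies of the $X_\tau^\pm$. So the dual of $\kappa$ is a summand of a tensor product $Q$ of copies of the $X_\tau^\pm$.

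By the first fundamental theorem of invariant theory, the invariants in $\cF\otimes Q$ are spanned by complete contractions. In such a contraction each factor of $Q$ is paired with an $x$, and the other $x$'s are paired with the $y$'s. Thus $\cF_\kappa$ is obtained from $\cP_\kappa$ by repeated multiplication by contractions of an $x$ with a $y$. These contractions span the space of polynomials $\sum\xi_{ab}(T)x_ay_b$ with $T\in\fp_Y$. Such a $T$ acts as multiplication by this polynomial plus an operator which lowers the degree. The lemma follows by induction on the degree.
\end{proof}

\begin{prop}\label{prop:local}
Let $\pi_\infty$ and $\pi'_\infty$ be irreducible unitary modules for $(\fg_X,K_X)$ and $(\fg_Y,K_Y)$, with $H^*(\pi_\infty)\ne0$. Let $\Psi_\infty:\cF\otimes\pi_\infty\to\pi'_\infty$ be a nonzero map which is invariant for $(\fg_X,K_X)$ and equivariant for $(\fg_Y,K_Y)$. Then $\alpha\mapsto\Psi_\infty(\varphi\cdot\alpha)$ is an injection
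\[
H^i(\pi_\infty)\longrightarrow H^{i+d}(\pi'_\infty).
\]
It is bijective if $X$ and $Y$ have the same signatures.
\end{prop}

\begin{proof}
Step 1. We show that the Casimir operator kills $\pi'_\infty$. Fix $\tau\in\Phi$. Let $C_X$ and $C_Y$ be the Casimir elements of $\End(X_\tau)$ and $\End(Y_\tau)$ for the trace forms. Let $Z$ be the image of $1\in\End(Y_\tau)$ under \eqref{eq:gl}. It is also the image of $-1\in\End(X_\tau)$.

By the Cauchy formula $\Sym(\Hom(X_\tau,Y_\tau))=\bigoplus_\lambda S_\lambda X_\tau^*\otimes S_\lambda Y_\tau$. On the summand indexed by $\lambda$, the elements $C_X$ and $C_Y$ act by $\sum\lambda_j(\lambda_j+n+1-2j)$ and $\sum\lambda_j(\lambda_j+m+1-2j)$. Therefore
\[
C_Y-C_X=(m-n)Z
\]
on $\Sym(V)$. Differential operators act faithfully on $\Sym(V)$, so the identity also holds on $\cF$. Both $C_X$ and the centre of $\fg_X$ kill $\pi_\infty$. Hence $Z$ and $C_Y$ kill $\pi'_\infty$, and $H^{i+d}(\pi'_\infty)=(\pi'_\infty\otimes\ext^{i+d}\fp_Y^*)^{K_Y}$.

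Step 2. We show that $\Psi_\infty$ is injective on $(\cP\otimes\pi_\infty)^{K_X}$. The Cauchy formula gives $\cP=\bigoplus\kappa\otimes\kappa'$ under $K_X\times K_Y$, where the $\kappa$ are pairwise distinct and so are the $\kappa'$. Thus
\[
(\cP\otimes\pi_\infty)^{K_X}=\bigoplus_\kappa\kappa'\otimes\Hom_{K_X}(\kappa^\vee,\pi_\infty).
\]
The kernel of $\Psi_\infty$ on this space is $K_Y$-stable. If it is nonzero, it contains $\kappa'\otimes e$ for some $\kappa$ and some nonzero $e:\kappa^\vee\to\pi_\infty$. Then $\Psi_\infty$ kills $\cP_\kappa\otimes e(\kappa^\vee)$. By Lemma~\ref{lem:generate} it kills $\cF_\kappa\otimes e(\kappa^\vee)$, and by $K_X$-invariance it kills $\cF\otimes e(\kappa^\vee)$. The vectors $f$ with $\Psi_\infty(\cF\otimes f)=0$ form a submodule of $\pi_\infty$. So $\Psi_\infty=0$, a contradiction.

Step 3. Let $\alpha\in(\pi_\infty\otimes\ext^i\fp_X^*)^{K_X}$ be nonzero. By Lemma~\ref{lem:graph}, $\varphi\cdot\alpha$ is a nonzero $K_Y$-invariant element of $(\cP\otimes\pi_\infty)^{K_X}\otimes\ext^{i+d}\fp_Y^*$. By Steps 1 and 2 its image is a nonzero cohomology class.

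Suppose that the signatures agree. The map $w\mapsto w^*$ identifies the data $(V,H)$ for $(X,Y,\delta)$ with those for $(Y,X,-\delta)$. Exchanging $X$ and $Y$ therefore gives an injection $H^i(\pi_\infty'^\vee)\to H^i(\pi_\infty^\vee)$. The contragredient of a unitary module is its complex conjugate, so the dimensions agree.
\end{proof}

\section{Rationality of Theta Kernel}

For $\phi\in\omega_f$ define the theta kernel by
\[
\Theta_\phi(g)=\theta\bigl(\omega(g)(\varphi\otimes\phi)\bigr)\in\ext^\nu\fp^*,\qquad g\in G(\A).
\]
By Lemmas~\ref{lem:closed} and \ref{lem:type}, it is a closed form of type $(\nu_\Phi,\nu_{\bar\Phi})$ on $S_U(X)\times S_{U'}(Y)$ whenever $U\times U'$ fixes $\phi$. On the connected component indexed by $g_f\in G(\A_f)$ it is the restriction of $\Theta_{\omega(g_f)\phi}$ to $\cD$. It is therefore enough to study the classes
\[
[\Theta_\phi]\in H^\nu(\Gamma\backslash\cD,\C)=H^\nu(\Gamma,\C),
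\]
where $\Gamma\subset G(k)$ is a torsion-free congruence subgroup and $\phi$ is fixed by $\Gamma$.

\subsection{Equivariant Line Bundles}
\label{sec:bundles}

Let $R$ be $\C$ or the ring $\Zb$ of algebraic integers. Let $A$ be an abelian scheme over $R$ and $\lambda:A\to A^\vee$ a symmetric isogeny. Let a group $\Gamma$ act on $A$ by automorphisms which preserve $\lambda$. Let $L$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is trivialised along the origin, and has a unique $\Gamma$-action which respects this trivialisation.

The bundle $L$ is nondegenerate. By \cite[\S16]{Mu} its cohomology on each fibre lies in a single degree $\nu$, and this degree is the same for all fibres. Hence $H^j(A,L)=0$ for $j\ne\nu$, and $H^\nu(A,L)$ is a finite projective $R$-module whose formation commutes with base change.

The global sections of the Godement resolution of $L$ form a complex of $R[\Gamma]$-modules. In the derived category it is isomorphic to $H^\nu(A,L)[-\nu]$. Restriction to the origin therefore gives a morphism $H^\nu(A,L)[-\nu]\to R$ in that category. Composing it with the maps $R\to H^\nu(A,L)$ defined by invariant vectors, we get
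\begin{equation}\label{eq:c}
c:H^\nu(A,L)^\Gamma\longrightarrow H^\nu(\Gamma,R).
\end{equation}
The construction is functorial for pullback by equivariant maps of ringed spaces which respect the origin. So $c$ commutes with isogenies, with base change in $R$, and with passage from the Zariski to the analytic topology. It also commutes with restriction to subgroups of $\Gamma$.

Call an $O_E$-lattice $\Lambda\subset W$ \emph{even} if $B(\Lambda,\Lambda)\subset2\Z$. Then $A_\Lambda=V/\Lambda$ is an abelian variety, since it is isogenous to a power of $\C^\Phi/O_E$. The Hermitian form $H/2$ defines a symmetric isogeny $\lambda$. The associated bundle $L_\Lambda$ has Appell--Humbert data $(H,1)$. Its smooth sections are the smooth functions $F$ on $V$ with
\begin{equation}\label{eq:automorphy}
F(w+l)=e^{\pi H(w,l)+\pi H(l,l)/2}F(w),\qquad l\in\Lambda .
\end{equation}
An element $g\in G(k)$ gives an isomorphism $(A_\Lambda,L_\Lambda)\to(A_{g\Lambda},L_{g\Lambda})$, which acts on sections by $F\mapsto F\circ g^{-1}$.

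\subsection{Comparison with Theta Kernel}

Let $\omega_f^\Lambda$ be the space of vectors in $\omega_f$ fixed by $\rho(\Lambda\otimes\hat\Z)$. Every $\phi$ lies in $\omega_f^\Lambda$ for some even $\Gamma$-stable $\Lambda$, as we see by taking multiples of one $\Gamma$-stable lattice.

\begin{prop}\label{prop:compare}
For even $\Lambda$ the cohomology of $L_\Lambda$ lies in degree $\nu=\dim V^-$. There are isomorphisms
\[
\omega_f^\Lambda\longrightarrow H^\nu(A_\Lambda,L_\Lambda),\qquad\phi\longmapsto u_\phi,
\]
compatible with shrinking $\Lambda$ and with the action of $G(k)$. If $\Gamma$ stabilises $\Lambda$ and fixes $\phi$, then $c(u_\phi)=[\Theta_\phi]$, up to a sign depending only on $\nu$.
\end{prop}

\begin{proof}
Step 1. For $\zeta\in\omega_\infty\otimes\omega_f^\Lambda$ and $w\in V$ put
\[
F_\zeta(w)=e^{\pi H(w,w)/2}\,\theta(\rho(w)\zeta).
\]
The invariance of $\theta$ under $\rho(l)$, for $l\in\Lambda$ embedded diagonally, gives \eqref{eq:automorphy}. The theta functional identifies $\omega$ with the space of smooth functions, with central character $\psi$, on the adelic Heisenberg group modulo its rational points \cite{We,Ca}. Taking invariants under $\Lambda\otimes\hat\Z$, we see that $\zeta\mapsto F_\zeta$ is an isomorphism onto $C^\infty(A_\Lambda,L_\Lambda)$. It is unitary up to a constant. Since $\theta$ is $G(k)$-invariant,
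\begin{equation}\label{eq:equivariance}
F_{\omega(g)\zeta}=F_\zeta\circ g^{-1},\qquad g\in G(k).
\end{equation}

Step 2. For real $s$ we have $\rho(w+sw')=e^{-\pi isB(w,w')}\rho(w)\rho(sw')$. So the antiholomorphic derivative of $\theta(\rho(w)\zeta)$ in the direction $w'$ is
\[
\theta(\rho(w)D(w')\zeta)-\tfrac{\pi}{2}H(w,w')\,\theta(\rho(w)\zeta).
\]
The second term is cancelled by the derivative of $e^{\pi H(w,w)/2}$. Hence the corresponding derivative of $F_\zeta$ is $F_{D(w')\zeta}$.

Identify $V$ with the space of constant $(0,1)$-forms by $w\mapsto H(w,\cdot)$. Then $\bar\partial$ becomes $\sum D(e_a)e_a-\sum D(f_b)f_b=d_0$. Thus the Dolbeault complex $\cE^\bullet$ of $L_\Lambda$ is
\[
\cE^\bullet=\cK^\bullet\otimes\omega_f^\Lambda .
\]
By \eqref{eq:equivariance}, the action of $G(k)$ on the left corresponds to the diagonal action on the right.

For the metric in which the $e_a$ and $f_b$ are orthonormal, the Laplacian is
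\[
\pi\sum_a\bigl(x_a\partial_{x_a}+e_a\iota(e_a)\bigr)+\pi\sum_b\bigl(y_b\partial_{y_b}+\iota(f_b)f_b\bigr).
\]
Its kernel on $\cK^\bullet$ is spanned by $1\otimes f_1\wedge\dots\wedge f_\nu$. Let $u_\phi$ be the class of this element tensored with $\phi$. By Hodge theory the cohomology lies in degree $\nu$, and $\phi\mapsto u_\phi$ is an isomorphism. It is clearly compatible with shrinking $\Lambda$.

Step 3. By Lemma~\ref{lem:closed}, $\tilde\varphi\otimes\phi$ defines a cocycle $\Xi_\phi$ of degree $\nu$ in the total complex $\Omega^\bullet(\cD,\cE^\bullet)$ of forms on $\cD$ with values in $\cE^\bullet$. Since $\cD$ is contractible, the inclusion of the constants $\cE^\bullet\to\Omega^\bullet(\cD,\cE^\bullet)$ is a quasi-isomorphism. Restriction to the base point inverts it on cohomology. At the base point, the part of $\tilde\varphi$ of degree zero on $\cD$ is $1\otimes f_1\wedge\dots\wedge f_\nu$. So the class of $\Xi_\phi$ is $u_\phi$.

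The form defined by $\tilde\varphi$ is $G(k_\infty)$-invariant. Hence $g\Xi_\phi=\Xi_{\omega(g)\phi}$, and so $gu_\phi=u_{\omega(g)\phi}$, for $g\in G(k)$.

Now let $\Gamma$ stabilise $\Lambda$ and fix $\phi$. Then $\Xi_\phi$ is a map of complexes of $\Gamma$-modules $\C[-\nu]\to\Omega^\bullet(\cD,\cE^\bullet)$. The target has cohomology in a single degree, so in the derived category this is the morphism defined by $u_\phi$. The Dolbeault resolution is an equivariant acyclic resolution and may be used to compute \eqref{eq:c}. In it, restriction to the origin is the map $\cE^\bullet\to\C$ which is $F\mapsto F(0)$ in degree zero and vanishes in higher degrees.

So $c(u_\phi)$ is represented by the image of $\Xi_\phi$ in $\Omega^\nu(\cD)^\Gamma$. The part of $\tilde\varphi$ of degree zero in $V$ is $\varphi$, and $F_\zeta(0)=\theta(\zeta)$. Therefore this image is $\Theta_\phi$.
\end{proof}

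We absorb the sign into the definition of $c$.

\subsection{Conjugation}

\begin{lemma}\label{lem:conjugate}
Let $\Lambda$ be an even $\Gamma$-stable lattice and let $\sigma\in\Aut(\C)$. Then the conjugate $(A_\Lambda^\sigma,L_\Lambda^\sigma)$, with its $\Gamma$-action, is isomorphic to the pair attached to some $\delta'$ with $\Phi(\delta')=\sigma\Phi$ and some $\Gamma$-stable lattice $\Lambda'\subset W$ which is even for $\delta'$.
\end{lemma}

\begin{proof}
Identify $W$ with $E^{mn}$ by an orthogonal basis, and let $h_j\in k^\times$ be the norms of the basis vectors. Let $A_0=\C^\Phi/O_E$. In the isogeny category it has the polarisation $\lambda_0$ with Riemann form $\frac12\tr_{E/\Q}(\delta z\bar z')$. In that category $A_\Lambda=A_0^{mn}$, the group $\Gamma$ acts through $\GL_{mn}(E)$, and $\lambda$ is diagonal with entries $\lambda_0\circ h_j$. This description is algebraic, so it is preserved by $\sigma$.

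The variety $A_0^\sigma$ has CM type $\sigma\Phi$. The map $\lambda_0^\sigma$ is a polarisation whose Rosati involution is complex conjugation on $E$. Choose an $E$-basis of $H_1(A_0^\sigma,\Q)$. Then the Riemann form of $\lambda_0^\sigma$ is $\frac12\tr_{E/\Q}(\delta'z\bar z')$ for some $\delta'=-\bar\delta'$, and its positivity says that $\Phi(\delta')=\sigma\Phi$.

Hence $H_1(A_\Lambda^\sigma,\Q)$ is $W$ as an $E[\Gamma]$-module, its complex structure is given by $\sigma\Phi$, and $\lambda^\sigma$ has Riemann form $\frac12\tr_{E/\Q}(\delta'h)$. Take $\Lambda'=H_1(A_\Lambda^\sigma,\Z)$. It is even because $\lambda^\sigma$ is a homomorphism. Finally $L_\Lambda^\sigma$ is the bundle associated to $\lambda^\sigma$.
\end{proof}

For a CM type $\Phi$ let $T_\Phi\subset H^\nu(\Gamma,\C)$ be the span of the classes $[\Theta_\phi]$. Here $\delta$ runs over the elements with $\Phi(\delta)=\Phi$, the characters run over the adapted pairs, and $\phi$ runs over the $\Gamma$-invariant vectors. The group $\Aut(\C)$ acts on $H^\nu(\Gamma,\C)=H^\nu(\Gamma,\Q)\otimes\C$ through the coefficients.

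\begin{prop}\label{prop:rational}
We have $\sigma T_\Phi=T_{\sigma\Phi}$ for all $\sigma\in\Aut(\C)$.
\end{prop}

\begin{proof}
By Prop.~\ref{prop:compare}, $T_\Phi$ is the sum of the images of the maps \eqref{eq:c} for the pairs $(A_\Lambda,L_\Lambda)$ with $\Phi(\delta)=\Phi$. These maps commute with base change by $\sigma$. Lemma~\ref{lem:conjugate} gives $\sigma T_\Phi\subset T_{\sigma\Phi}$. Applying this to $\sigma^{-1}$ gives equality.
\end{proof}

\section{Theta Correspondence}

\subsection{Lifting of Cohomology Classes}
\label{sec:lifting}

Let $X$ and $Y$ be anisotropic. For an irreducible $\pi\subset\cA_X$, the theta lift $\theta_X^Y(\pi)\subset\cA_Y$ is spanned by the functions
\begin{equation}\label{eq:lift}
g_2\longmapsto\int_{[G(X)]}\theta\bigl(\omega(g_1,g_2)\zeta\bigr)f(g_1)\,dg_1,
\qquad\zeta\in\cF\otimes\omega_f,\quad f\in\pi .
\end{equation}
It is automatically cuspidal, so by \cite{Wu} it is zero or irreducible.

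For $\phi\in\omega_f$ we define $\theta_\phi:H^i(X,\C)\to H^{i+d}(Y,\C)$ by
\[
\theta_\phi(\alpha)=\vol(U)\int_{S_U(X)}\Theta_\phi\wedge\alpha
\]
for any sufficiently small $U$. Suppose that $\alpha\in(\pi\otimes\ext^i\fp_X^*)^{K_X}$ is a harmonic form. Up to a nonzero constant, $\theta_\phi(\alpha)$ is then obtained by applying \eqref{eq:lift} to the coefficients of $(\varphi\cdot\alpha)\otimes\phi$.

Let $\pi_f$ be an irreducible admissible representation of $G(X)(\A_f)$. Put
\[
M^i(\pi_f)=\Hom_{G(X)(\A_f)}(\pi_f,H^i(X,\C)).
\]
The group $G(X)(\A_f)$ acts on $H^i(X,\Q)$ by morphisms of Hodge structures. So $M^i(\pi_f)$ is a finite-dimensional representation of $\MT$. This is what we mean by the Hodge structure of $\pi_f$. By \eqref{eq:matsushima}, each irreducible $\pi\subset\cA_X$ with finite part $\pi_f$ contributes a subspace $M^i(\pi)\cong H^i(\pi_\infty)$, and these subspaces span $M^i(\pi_f)$.

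We use Howe duality \cite{Ho,Wa,Mi,GT} in the following form. Given $\pi_f$, there is at most one irreducible $\pi'_f$ admitting a nonzero map $\Psi_f:\omega_f\otimes\pi_f\to\pi'_f$ which is invariant for $G(X)(\A_f)$ and equivariant for $G(Y)(\A_f)$. The map is unique up to a scalar, and $\pi'_f$ determines $\pi_f$. The same holds at infinity. We call $\pi'_f$ the \emph{local lift} of $\pi_f$.

Suppose that $\pi'_f$ exists. Since $H^{i+d}(Y,\C)$ is semisimple, there is a unique linear map
\begin{equation}\label{eq:vartheta}
\vartheta:M^i(\pi_f)\to M^{i+d}(\pi'_f)\quad\text{with}\quad
\vartheta(\mu)\bigl(\Psi_f(\phi\otimes f)\bigr)=\theta_\phi(\mu(f)).
\end{equation}

Finally we recall the nonvanishing criterion. Let $m\ge n$. Let $\pi$ be tempered at the finite places and a discrete series at the real places. Then $\theta_X^Y(\pi)\ne0$ if and only if the local lifts exist at all places and
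\begin{equation}\label{eq:Lvalue}
L^S(s,\pi_f\times\chi_1)\ \text{ does not vanish at }\ s=\tfrac12(m-n+1).
\end{equation}
Here $L^S$ is the partial standard $L$-function, twisted by the splitting character. The criterion follows from the Rallis inner product formula for anisotropic $Y$ (see \cite{GQT,Ya}) and from \cite[\S7]{Ic}. The latter shows that the local integrals in that formula converge, and are nonzero exactly when the local lifts exist. This part of \cite{Ic} is unconditional. We need the criterion only for Cor.~\ref{cor:tempered}.

\subsection{Main Theorems}

We fix $\delta$ and an adapted pair, and put $\Phi=\Phi(\delta)$.

\begin{thm}\label{thm:hodge}
Let $X$ and $Y$ be anisotropic, of any dimensions and signatures. Let $\phi\in\omega_f$ be fixed by $U\times U'$. Then $\theta_\phi$, restricted to level $U$, is a complex linear combination of maps $\alpha\mapsto F(\alpha\otimes\varepsilon_\Phi)$, where
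\[
F:H^i(S_U(X),\Q)\otimes N\longrightarrow H^{i+d}(S_{U'}(Y),\Q)
\]
is a morphism of rational Hodge structures. In particular
\[
g\,\theta_\phi(\alpha)=\eta_\Phi(g)\,\theta_\phi(g\alpha),\qquad g\in\MT .
\]
If $X$ and $Y$ have the same signatures, then $[\Theta_\phi]$ is a linear combination of rational Hodge classes on $S_U(X)\times S_{U'}(Y)$.
\end{thm}

\begin{thm}\label{thm:embed}
Let $X$ and $Y$ be anisotropic and satisfy \eqref{eq:signature}. Let $\pi_f$ have local lift $\pi'_f$. Let $\pi$ run over the irreducible subrepresentations of $\cA_X$ with finite part $\pi_f$ and $M^i(\pi)\ne0$. Then
\begin{enumerate}
\item $\vartheta:M^i(\pi_f)\otimes\eta_\Phi\to M^{i+d}(\pi'_f)$ is $\MT$-equivariant;
\item the kernel of $\vartheta$ is the sum of those $M^i(\pi)$ for which $\theta_X^Y(\pi)=0$;
\item if the signatures agree and $\theta_X^Y(\pi)\ne0$, then $\vartheta$ maps $M^i(\pi)$ bijectively onto $M^i(\theta_X^Y(\pi))$.
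\end{enumerate}
\end{thm}

We call $\pi_f$ \emph{tempered} if its local components are tempered and it occurs in $H^i(X,\C)$ for $i=d_X$ and for no other $i$.

\begin{cor}\label{cor:tempered}
Let $X$ and $Y$ be anisotropic and satisfy \eqref{eq:signature}, and let $\pi_f$ be tempered. Assume that the local lift $\pi'_f$ exists and that \eqref{eq:Lvalue} holds. Then there is an embedding of Hodge structures
\[
M^{d_X}(\pi_f)\otimes\eta_\Phi\hookrightarrow M^{d_X+d}(\pi'_f).
\]
The second assumption is automatic if $m\ge n+2$, and both are automatic if $m\ge2n+2$. If the signatures agree and $\pi'_f$ is also tempered, the embedding is an isomorphism $M^{d_X}(\pi_f)\cong M^{d_X}(\pi'_f)$.
\end{cor}

\begin{rmk}
These are statements about rational Hodge structures. Let $H(\pi_f)$ be the smallest rational subspace of $H^i(X,\Q)$ whose complexification contains the $\pi_f$-isotypic part, and define $H(\pi'_f)$ likewise. Let $P$ be a simple Hodge substructure of $H(\pi_f)$. Then $P_\C$ has a nonzero equivariant map to $M^i(\pi_f)$. If $\vartheta$ is injective, it also has one to $(H(\pi'_f)\otimes N^\vee)_\C$. Morphisms of representations commute with extension of scalars, so $P$ embeds in $H(\pi'_f)\otimes N^\vee$ over $\Q$.
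\end{rmk}

\begin{rmk}
Let $X$ and $Y$ have signatures $(1,1)$ and $(2,1)$ at one real place and be positive definite at the others. Then $d=1$ and $N$ is the first cohomology of a CM abelian variety. The theorems say that the classes lifted from $H^1$ of the Shimura curve to $H^2$ of the Picard modular surface lie in a rational Hodge structure which is a quotient of a sum of copies of $H^1(\text{curve})\otimes N$.
\end{rmk}

The last theorem needs no assumption on $X$ or $Y$.

\begin{thm}\label{thm:integral}
There are a $G(k)$-stable $\Zb$-submodule $\omega_{\Zb}\subset\omega_f$ with $\omega_{\Zb}\otimes_{\Zb}\C=\omega_f$, and a $G(k)$-equivariant $\Zb$-linear map
\[
\omega_{\Zb}\longrightarrow\varinjlim_\Gamma H^\nu(\Gamma,\Zb)
\]
whose complexification is $\phi\mapsto[\Theta_\phi]$. The limit is over the congruence subgroups of $G(k)$. If $\Gamma$ fixes $\phi$, the class of $\phi$ is defined at level $\Gamma$.
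\end{thm}

\begin{rmk}
Let $X$ be anisotropic, and let $\Gamma_X\times\Gamma_Y$ be torsion-free and fix $\phi\in\omega_{\Zb}$. Take the cup product with the integral class of $\phi$ and then integrate over $\Gamma_X\backslash\cD_X$. This gives a theta lift $H^i(\Gamma_X,R)\to H^{i+d}(\Gamma_Y,R)$ for every $\Zb$-algebra $R$, for example for $R=\overline{\mathbb F}_p$ with any prime $p$. We make no claim about its nonvanishing modulo $p$.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Let $\Gamma\backslash\cD$ be a component of $S=S_U(X)\times S_{U'}(Y)$. The restriction of $[\Theta_\phi]$ to it lies in $T_\Phi$. On a compact K\"ahler manifold the class of a closed form of pure type has that type. So Lemma~\ref{lem:type} shows that $T_{\Phi'}$ has type $(\nu_{\Phi'},\nu_{\bar\Phi'})$ for every CM type $\Phi'$.

Let $E_\Phi\subset\C$ be the reflex field, so that $\Aut(\C/E_\Phi)$ is the stabiliser of $\Phi$. By Prop.~\ref{prop:rational} this group preserves $T_\Phi$. Hence $T_\Phi$ is spanned by classes $z\in H^\nu(\Gamma,E_\Phi)$. For such a $z$ define a linear map $N_\C\to H^\nu(\Gamma,\C)$ by
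\[
\varepsilon_{\sigma\Phi}\longmapsto\sigma z\qquad(\sigma\in\Aut(\C)),
\]
and by zero on the other basis vectors. It is well defined and commutes with $\Aut(\C)$, so it is defined over $\Q$. By Prop.~\ref{prop:rational} we have $\sigma z\in T_{\sigma\Phi}$. So the map is a morphism of rational Hodge structures $N(-d_X)\to H^\nu(\Gamma,\Q)$.

Summing over the components, we obtain
\[
[\Theta_\phi]=\sum_jc_j\,F_j(\varepsilon_\Phi)
\]
with $c_j\in\C$ and morphisms of Hodge structures $F_j:N(-d_X)\to H^\nu(S,\Q)$. Pullback from $S_U(X)$ and cup product are morphisms of Hodge structures. So is integration $H^{i+\nu}(S,\Q)\to H^{i+d}(S_{U'}(Y),\Q)(-d_X)$. Composing these gives the first assertion, and the second follows from the definition of $\eta_\Phi$. If the signatures agree, then $N$ has type $(0,0)$ and the image of each $F_j$ consists of Hodge classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
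Part (1) follows from Thm.~\ref{thm:hodge} and \eqref{eq:vartheta}.

For the other parts, write
\[
M^i(\pi_f)=\bigoplus_{\pi_\infty}H^i(\pi_\infty)\otimes J(\pi_\infty),\qquad
J(\pi_\infty)=\Hom(\pi_\infty\otimes\pi_f,\cA_X).
\]
If $\pi_\infty$ has no local lift, then all the corresponding global lifts vanish, and so does $\vartheta$ on that summand. Otherwise fix a nonzero $\Psi_\infty:\cF\otimes\pi_\infty\to\pi'_\infty$.

Let $j\in J(\pi_\infty)$. By irreducibility of the lift and Howe duality, the map \eqref{eq:lift} on the image of $j$ equals $\ell(j)\circ(\Psi_\infty\otimes\Psi_f)$ for a unique
\[
\ell(j)\in\Hom(\pi'_\infty\otimes\pi'_f,\cA_Y).
\]
The map $\ell$ is linear, and $\ell(j)=0$ exactly when the image of $j$ has zero theta lift. If $\ell\ne0$, then $\pi'_\infty$ is unitary.

By the description of $\theta_\phi$ in Sec.~\ref{sec:lifting}, the restriction of $\vartheta$ to this summand is, up to a nonzero constant,
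\[
\alpha\otimes j\longmapsto\Psi_\infty(\varphi\cdot\alpha)\otimes\ell(j).
\]
By Prop.~\ref{prop:local} its kernel is $H^i(\pi_\infty)\otimes\ker\ell$. Distinct $\pi_\infty$ have distinct lifts $\pi'_\infty$, so the images of the summands are linearly independent. This proves (2). Part (3) follows from the same formula and the last assertion of Prop.~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tempered}]
Let $\pi$ contribute to $M^{d_X}(\pi_f)$. Then $\pi_\infty$ has cohomology only in the middle degree, so it is a discrete series \cite{VZ}.

We check that it has a local lift. Measure weights at $v$ so that the variables $x_a$ have positive weight. The symmetrised oscillator action of $G(X)(k_v)$ is then ours twisted by $\det^{m/2}$. In that normalisation the Harish-Chandra parameter to be lifted has the entries
\[
\tfrac12(m+n+1)-j,\qquad 1\le j\le n,
\]
in some order. Li \cite{Li} proved that a discrete series of $\rU(r,s)$ whose entries are all at least $\frac12(m-n+1)$ lifts to $\rU(p,q)$ whenever $r\le p$ and $s\le q$; see also \cite[\S4.3]{Ic}. This applies by \eqref{eq:signature}.

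The nonvanishing criterion now gives $\theta_X^Y(\pi)\ne0$ for every such $\pi$. By Thm.~\ref{thm:embed}, $\vartheta$ is an embedding.

If $m\ge n+2$, the Euler product in \eqref{eq:Lvalue} converges absolutely, because $\pi_f$ is tempered. If $m\ge2n+2$, the pair is in the stable range at every finite place, so the local lifts exist.

Finally let the signatures agree and let $\pi'_f$ be tempered. Pairing $\theta_X^Y(\pi)$ with its complex conjugate shows that this conjugate has a nonzero lift to $G(X)$ by the same kernel. So the assumptions of the corollary hold for $\pi_f'^\vee$, with $X$ and $Y$ exchanged as in the proof of Prop.~\ref{prop:local}. Hence $\dim M^{d_X}(\pi_f'^\vee)\le\dim M^{d_X}(\pi_f^\vee)$. By complex conjugation $\dim M^{d_X}(\pi'_f)\le\dim M^{d_X}(\pi_f)$, so $\vartheta$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Each $A_\Lambda$ has complex multiplication. So it is defined over $\overline\Q\subset\C$ and has potentially good reduction everywhere \cite{ST}. It therefore extends uniquely to an abelian scheme over $\Zb$, and homomorphisms between such varieties extend too. This applies to $\lambda$, to the isomorphisms given by $G(k)$, and to the isogenies $A_{\Lambda'}\to A_\Lambda$ for $\Lambda'\subset\Lambda$.

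By Sec.~\ref{sec:bundles}, the cohomology of $L_\Lambda$ over $\Zb$ is a projective $\Zb$-form of $H^\nu(A_\Lambda,L_\Lambda)$. Transport it to $\omega_f^\Lambda$ by Prop.~\ref{prop:compare}. These modules increase as $\Lambda$ shrinks, and they are permuted by $G(k)$. Let $\omega_{\Zb}$ be their union. Then $\omega_{\Zb}\otimes_{\Zb}\C=\omega_f$.

Let $\phi\in\omega_{\Zb}$ be fixed by $\Gamma$. Choose a sufficiently small even $\Gamma$-stable $\Lambda$, and send $\phi$ to $c(u_\phi)\in H^\nu(\Gamma,\Zb)$. By the functoriality of \eqref{eq:c}, this class is independent of $\Lambda$, compatible with shrinking $\Gamma$, and equivariant for $G(k)$. By base change and Prop.~\ref{prop:compare}, its image in $H^\nu(\Gamma,\C)$ is $[\Theta_\phi]$.
\end{proof}

\end{document}
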